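\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\DV}{\mathbb{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\SH}{\mathcal{S}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CX}{\mathcal{C}}
\newcommand{\q}{\mathsf{q}}
\newcommand{\ttt}{\mathsf{t}}
\newcommand{\aaa}{\mathsf{a}}
\newcommand{\s}{\mathbf{s}}
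\newcommand{\rr}{\mathfrak{r}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Double affine Hecke algebras for log Calabi--Yau surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach a double affine Hecke algebra (DAHA) of every rank to each affine log Calabi--Yau surface with maximal boundary.
It is an intersection of cyclotomic DAHAs inside Cherednik's algebra for $GL_n$.
We prove that it satisfies a PBW theorem over $\ZZ$ and at all parameters, that it deforms the wreath product of the quantized surface, and that it does not depend on the choice of toric model.
For elliptically fibered surfaces, the same construction yields quantum integrable systems of Ruijsenaars--Schneider type.
\end{abstract}

\maketitle

\section{Introduction}
Symplectic reflection algebras exist for all wreath products $\Sigma_n\wr\Gamma$ with $\Gamma\subset SL_2(\CC)$ finite \cite{EG}, but their double affine counterparts have been found one family at a time.
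Cherednik's DAHA of $GL_n$ \cite{Ch} deforms $\OO(U)^{\otimes n}\rtimes\Sigma_n$ for $U=(\CC^\times)^2$.
The cyclotomic DAHA of Braverman--Etingof--Finkelberg \cite{BEF} does the same for the surfaces $uw=p(z)$, $z\neq0$.
Wen \cite{Wen} identified its spherical subalgebra with a quantized multiplicative quiver variety, and thereby with a quantization of the integrable systems of Chalykh--Fairon \cite{CF}.
Behind that work lie two questions.
In what generality do DAHAs exist?
Which integrable systems of Ruijsenaars--Schneider type do they carry, in particular for complex reflection groups?

The surfaces just mentioned are \textit{log Calabi--Yau with maximal boundary}: they are complements $U=Y\setminus D$ of an anticanonical cycle of rational curves $D$ in a smooth projective rational surface $Y$.
Such a \textit{Looijenga pair} $(Y,D)$ is \textit{positive} if $D$ is not negative semidefinite, which is the case whenever $U$ is affine.
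After blowing up nodes of $D$, every pair is obtained from a toric surface by blowing up $N$ points on its boundary \cite{GHK}.
Such a \textit{toric model} is recorded by a \textit{seed} $\s=(v_1,\ldots,v_N)$ of primitive vectors in $\ZZ^2$, together with parameters $\aaa_1,\ldots,\aaa_N$ locating the points.
The cyclotomic DAHA belongs to the case where all $v_i$ are equal.

The DAHA $\HH_n$ of $GL_n$ has a projective $SL_2(\ZZ)$-symmetry, so it contains a copy of the cyclotomic DAHA for every primitive direction.
Let $\HH_n^v$ be the copy in direction $v$ whose parameters are the $\aaa_i$ with $v_i=v$.
We study
\[
\HH_n(\s):=\bigcap_{v\in\s}\HH_n^v\ \subset\ \HH_n
\qquad\text{over}\qquad
\LL:=\ZZ[\q^{\pm1},\ttt^{\pm1},\aaa_1^{\pm1},\ldots,\aaa_N^{\pm1}].
\]
For $n\geq2$ this intersection is not transverse, and a priori it could collapse as soon as $\ttt\neq1$.
Our main result says that it does not.

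\begin{main}
Let $n\geq 1$.
\begin{enumerate}
\item Let $\s$ be the seed of a positive pair.
Then $\HH_n(\s)$ is free over $\LL$, with a basis of PBW type, and the intersection commutes with every specialization of the parameters.
At $\ttt=1$ it is $\HH_1(\s)^{\otimes n}\rtimes\Sigma_n$, and at $\q=\ttt=1$ it is $\OO(U)^{\otimes n}\rtimes\Sigma_n$.
\item Mutations of seeds lift to isomorphisms of these algebras.
For given $\q$ and $\ttt$, the algebra of a positive pair therefore depends only on the pair and an orientation of $D$.
\item Let $\s$ instead be an elliptic seed with very general balanced parameters (Definition \ref{EllDef}), so that $U$ is elliptically fibered over a line.
Then the spherical subalgebra of the intersection over $\CC(\q,\ttt)$ is a polynomial ring on $n$ commuting $\q$-difference operators in $n$ variables.
\end{enumerate}
\end{main}

\noindent
Seeds with three directions summing to zero, of multiplicities $l_1,l_2,l_3$, illustrate the theorem.
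If $\sum1/l_j>1$, they give a DAHA for $\Sigma_n\wr\Gamma$ for every finite $\Gamma\subset SL_2(\CC)$, in the sense explained in \ref{Klein}.
If $\sum1/l_j=1$, they give integrable systems of types $\widetilde E_6,\widetilde E_7,\widetilde E_8$.
These are natural candidates for relativistic versions of the crystallographic Calogero--Moser systems \cite{EFMV} of the complex reflection groups $G(m,1,n)$, $m=3,4,6$.

Let us place this among earlier results.
Etingof--Oblomkov \cite{EO} constructed a \textit{formal} deformation of the wreath product of a quantized affine symplectic surface.
They expected a non-formal one when the Poisson bracket extends by zero to the boundary of a compactification.
Besides \cite{Ch,BEF}, explicit multiplicative examples are Sahi's algebra \cite{Sahi} and the generalized DAHAs of Etingof--Gan--Oblomkov \cite{EGO}, for which a formal PBW theorem is proved in \textit{loc.\ cit.}
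Rains \cite{Rains} deformed symmetric powers of rational surfaces with a \textit{smooth} anticanonical curve; his construction contains van Diejen's integrable system \cite{vD}, an elliptic analogue of part (3).
In rank one, non-formal quantizations of positive pairs are due to Bousseau \cite{Bou}, and \cite{BC} relates an orbifold version to the $A_1$ spherical DAHA.

We work throughout in the skein model of Morton--Samuelson \cite{MS}, where a cyclotomic subalgebra is attached to a curve on the torus.
Any convex polygon gives a filtration of $\HH_n$, and positivity lets us choose the polygon so that the leading terms forbidden by different curves lie in disjoint cones.
This bounds the intersection from above.
For the lower bound, we show that the obstructions to deforming an element involve only two curves at a time, and for two curves we write down enough elements by hand.
In part (3), the remaining obstructions lie in a cohomology group on which fiberwise inversion acts by $-1$.
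Part (2) lets us quantize this inversion, which forces them to vanish.

Several ideas are borrowed.
Defining an algebra as an intersection of neighboring charts, and the standard monomials of Lemma \ref{TwoLem}, come from \cite{BFZ}.
The disjoint cones are Symington's cuts \cite{Sym}.
Seeds appear as curves on a torus in \cite{STW}, and inserting loops at crossings is a form of Kontsevich's noncommutative mutation (cf.\ \cite{BR}).
The conjugation in Section \ref{MutSec} is the one used in \cite{BEF,Wen} to produce $\q$-Dunkl operators.
Lemma \ref{Straight} adapts the usual induction on crossings in skein theory \cite{Prz}.

We do not compute rational or non-relativistic limits, and we do not compare our algebras with those of \cite{Sahi,EGO}.
We also leave open a Harish-Chandra isomorphism in the style of \cite{Wen} for general seeds.

\subsection*{Notation}
We write $\Lambda=\ZZ^2$, $[k]_+=\max(k,0)$, and $k_v(m)=\det(m,v)$.
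The rank $n$ is fixed and usually omitted.
``$v\in\s$'' runs over the distinct vectors of $\s$, $l_v$ is the multiplicity of $v$, and
\[
p_v(z):=\prod_{i\,:\,v_i=v}(1+\aaa_iz).
\]
Subscripts denote base change.
Given a field of characteristic zero containing nonzero values of the $\aaa_i$, we adjoin an indeterminate $\xi$ to get a field $\kappa$ and set
\[
\DV:=\kappa[[\varpi]],\qquad \q=1+\varpi,\qquad \ttt=1+\xi\varpi .
\]
A bar denotes reduction modulo $\varpi$.
Until Section \ref{IntSec} the $\aaa_i\in\kappa$ are indeterminates, so that $\LL\subset\DV$.

\section{Cyclotomic subalgebras}

\subsection{$GL_n$-DAHA}

\subsubsection{The skein model}\label{Skein}
Let $\TT=\RR^2/\Lambda$ and let $\Delta$ be a small disc about $0$ containing a base configuration of $n$ nonzero points.
A \textit{braid} is a loop in the space of unordered $n$-point configurations in $\TT\setminus\{0\}$; in a product, the right factor is traversed first.
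Let $\HH$ be the group algebra of braids over $\LL$ modulo two local relations.
A half twist $T$ of two neighboring points satisfies $T-T^{-1}=\ttt-\ttt^{-1}$, and a small loop of one point around $0$ equals $\q$.
By \cite{MS}, $\HH$ is the DAHA of $GL_n$.
It is $\Lambda$-graded by total displacement.

Let $C\subset\TT\setminus\Delta$ be an oriented simple closed curve of primitive class $v$; it is determined by $v$ up to isotopy.
A crossing of $C$ is \textit{forward} if it goes in the direction of increasing $k_v$, and \textit{backward} otherwise.
The choice of $C$ gives the following form of Cherednik's presentation.
The generators are half twists $T_1,\ldots,T_{n-1}$, commuting elements $X_1^{\pm1},\ldots,X_n^{\pm1}$, and $\pi^{\pm1}$.
The braid $X_j$ takes the $j$th point once around, parallel to $C$.
The braid $\pi$ moves every point to the position of the next one, the last point crossing $C$ forward.
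We place $0$ before the first point, so that $X_n$ is isotopic to a loop along $C$.
Besides the Hecke relations among the $T_i$, the relations are
\begin{gather*}
T_iX_iT_i=X_{i+1},\qquad T_iX_j=X_jT_i\ \ (j\neq i,i+1),\\
\pi T_i=T_{i+1}\pi,\qquad \pi^nT_i=T_i\pi^n,\qquad \pi X_i=X_{i+1}\pi\ \ (i<n),\qquad \pi X_n=\q X_1\pi .
\end{gather*}
These formulas fix the senses of rotation in the local relations.
Our $\q$ is the $\q^{-2}$ of \cite{Wen}.
At $\ttt=1$, $\HH$ is the wreath product of the quantum torus $\HH_1$, and $\overline{\HH}=\kappa[\Lambda]^{\otimes n}\rtimes\Sigma_n$.

\subsubsection{Polynomial representation}
Let $\mathcal R$ be the localization of $\LL[x_1^{\pm1},\ldots,x_n^{\pm1}]$ at all $x_i-\q^kx_j$, $i\neq j$.
Let $\DD=\mathcal R\rtimes(\ZZ^n\rtimes\Sigma_n)$, where the generators $y_i$ of $\ZZ^n$ satisfy $y_ix_j=\q^{\delta_{ij}}x_jy_i$.
The polynomial representation \cite{Ch} is the homomorphism $\rr:\HH\to\DD$ with
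\[
\rr(X_i)=x_i,\qquad
\rr(T_i)=\ttt s_i+\frac{\ttt-\ttt^{-1}}{x_i/x_{i+1}-1}(s_i-1),\qquad
\rr(\pi)=y_1\omega ,
\]
where $\omega$ is the cycle $i\mapsto i+1$.
Modulo $\varpi$ it is the evident embedding of $\kappa[\Lambda]^{\otimes n}\rtimes\Sigma_n$.
When $\sum_w\ttt^{2l(w)}$ is invertible, $e$ denotes the symmetrizer of the finite Hecke algebra.
Over $\CC(\q,\ttt)$, the spherical subalgebra $e\HH e$ acts faithfully on symmetric Laurent polynomials by $\q$-difference operators with rational coefficients.

\subsection{Polygon filtrations}
By a \textit{polygon} we mean a compact convex polygon $P\subset\RR^2$ with $0$ in its interior.
Its gauge $\phi(m)=\min\{r\geq0\mid m\in rP\}$ is convex.
For $\lambda\in\Lambda^n$, put $\phi(\lambda)=\sum_i\phi(\lambda_i)$.
Only finitely many $\lambda$ have $\phi(\lambda)$ below a given bound.

\subsubsection{Straight braids}
Choose $u_1,\ldots,u_n,u_1',\ldots,u_n'\in\RR^2$ such that no three of these points and $0$ are collinear.
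For small $\eps>0$, the points $\eps u_i,\eps u_i'\in\TT$ are called \textit{marked}.
An \textit{$\eps$-path} $\gamma$ consists of piecewise linear paths in $\RR^2$ from $\eps u_i$ to $\lambda_i+\eps u'_{\sigma(i)}$, for some $\lambda\in\Lambda^n$ and $\sigma\in\Sigma_n$, that project to a path of configurations in $\TT\setminus\{0\}$.
We take $\{\eps u_i\}$ as the base configuration and close $\gamma$ up by $\eps$ times a fixed planar path from $\{u_i'\}$ to $\{u_i\}$.
This gives a class $[\gamma]\in\HH$.
Let $|\gamma|$ be the total length of the $n$ paths, measured with $\phi$.

Let $b^\eps_{\lambda,\sigma}$ be the $\eps$-path in which the points move along straight segments, one at a time and in the order $1,\ldots,n$.
Such a segment can meet a lift of $0$, or of a marked point other than its own ends, only when $\eps$ is a root of one of countably many nonzero quadratic polynomials.
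We call the other values of $\eps$ \textit{generic}.
For fixed $(\lambda,\sigma)$ only finitely many polynomials matter, so $[b^\eps_{\lambda,\sigma}]$ is constant for small $\eps$.
Call this element $b_{\lambda,\sigma}$.

\begin{lem}\label{Straight}
Let $\eps$ be generic.
If $|\gamma|<d$, then $[\gamma]$ lies in the span $W$ of the $[b^\eps_{\lambda,\sigma}]$ with $|b^\eps_{\lambda,\sigma}|<d$.
\end{lem}

\begin{proof}
Paths with $|\gamma|<d$ have bounded Euclidean length.
Choose $r>0$ so that any disc of radius $r$ embeds in $\TT$ and contains at most one marked point.
There is a $\delta>0$ such that each of the $n$ arcs of any such $\gamma$ has one of the following properties:
\begin{enumerate}
\item[(a)] some subarc of Euclidean length at most $r$ is longer than its chord by at least $\delta$;
\item[(b)] the arc lies in a convex neighborhood of its chord which contains no lift of $0$ or of a marked point other than its own ends.
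\end{enumerate}
Indeed, only finitely many chords occur.
By Arzel\`a--Ascoli, a sequence of arcs violating (a) with $\delta\to0$ has a subsequence converging uniformly to a locally straight arc, that is, to the chord.

Perturb $\gamma$ so that its $n$ curves in $\TT$ are in general position.
We induct first on the least $M$ such that $\gamma$ has Euclidean length less than $M\delta$, and then on the number of double points of the curves.

Modulo $W$, the class $[\gamma]$ does not depend on the speeds at which the curves are traversed.
To see this, join two timings by a generic family.
Finitely many collisions occur, each at a double point of two distinct curves.
By the Hecke relation, the classes before and after a collision differ by $\pm(\ttt-\ttt^{-1})[\gamma_0]$, where $\gamma_0$ is obtained by smoothing that double point.
Cutting the two corners increases neither length, and $\gamma_0$ has one double point fewer.
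Thus $[\gamma_0]\in W$.

Suppose an arc satisfies (a), and consider a disc of radius $r$ containing the subarc.
Let the corresponding point move before all the others if the disc contains no $\eps u_k$, and after all the others if it does.
In both cases no other point is in the disc while it moves.
We may then replace the subarc by its chord, slightly perturbed, which changes the class by a power of $\q$ at most.
This lowers $M$ and preserves $|\gamma|<d$, so $[\gamma]\in W$.
If all arcs satisfy (b), let the points move in the order $1,\ldots,n$.
The path is then homotopic to some $b^\eps_{\lambda,\sigma}$, and $|b^\eps_{\lambda,\sigma}|\leq|\gamma|$ by convexity.
\end{proof}

\subsubsection{The filtration}
Let $F_d\subset\HH$ be the span of the $b_{\lambda,\sigma}$ with $\phi(\lambda)\leq d$, and define $F_{<d}$ similarly.

\begin{prop}\label{Filt}
We have the following:
\begin{enumerate}
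\item If $d<d'$ and $\eps$ is generic and small enough, then $[\gamma]\in F_{d'}$ for every $\eps$-path with $|\gamma|<d$.
\item The $b_{\lambda,\sigma}$ form an $\LL$-basis of $\HH$. Moreover, $F_dF_{d'}\subset F_{d+d'}$, and $F_0$ is the finite Hecke algebra.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) follows from Lemma \ref{Straight}, since finitely many $\lambda$ are involved and $|b^\eps_{\lambda,\sigma}|=\phi(\lambda)+O(\eps)$.
A given braid is represented by $\eps$-paths of bounded length as $\eps\to0$, so the $b_{\lambda,\sigma}$ span.
Their images in $\DD_\DV$ reduce modulo $\varpi$ to the distinct elements of $\Lambda^n\rtimes\Sigma_n$, so they are independent.
For the last two claims, apply (1) to a concatenation of straight braids and to a braid inside $\Delta$.
\end{proof}

Let $M$ be an $\LL$-module and $0\neq f\in\HH\otimes M$.
We call $\lambda$ \textit{leading} for $f$ if it maximizes $\phi$ among the $\lambda$ for which some $b_{\lambda,\sigma}$ occurs in $f$.
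The same polygon filters $\kappa[\Lambda]$ by giving $x^m$ the degree $\phi(m)$.

\subsection{The subalgebra attached to a curve}

\subsubsection{Weighted braids}
Let $\gamma$ be a braid transverse to $C$, with at most one point on $C$ at any time, and let $p$ be a Laurent polynomial.
At each forward crossing, insert $p(C)$, where $C^k$ means that the crossing point runs $k$ times around $C$ while the other points wait.
Call the resulting element $\gamma^{C,p}$, and let $\HH^{C,p}\subset\HH$ be the span of all of these.

Braids that avoid $C$ give the affine Hecke algebra generated by the $T_i$ and $X_j^{\pm1}$.
Up to such braids, every crossing is $\pi^{\pm1}$.
Hence $\HH^{C,p}$ is the subalgebra generated by
\begin{equation}\label{Gens}
T_i,\qquad X_j^{\pm1},\qquad \pi^{-1},\qquad \pi\,p(X_n).
\end{equation}
Up to exchanging the two lattices of the DAHA, this is the cyclotomic DAHA of \cite{BEF}.
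It does not change when $p$ is multiplied by a unit of $\LL[z^{\pm1}]$.
For $v\in\s$ we put $\HH^v:=\HH^{C,p_v}$, where $C$ has class $v$.
Its reduction is $\BB_v^{\otimes n}\rtimes\Sigma_n$, where
\[
\BB_v:=\operatorname{span}\big\{x^mp_v(x^v)^{[k_v(m)]_+}\ \big|\ m\in\Lambda\big\}\subset\kappa[\Lambda].
\]

\subsubsection{Cuts}\label{Cuts}
A polygon $P$ is \textit{adapted} to $v$ if it has an edge on a line $k_v=c_v>0$ which has lattice length exactly $l_vc_v$ and whose ends lie on rays of irrational slope.
Let $S_v$ be the open cone over that edge.
We say $\lambda\in\Lambda^n$ \textit{avoids} $S_v$ if no $\lambda_i$ lies in $S_v$.

For $k>0$, the cone $S_v$ contains exactly $l_vk$ consecutive lattice points of the row $k_v=k$.
The extreme coefficients of $p_v$ are units, so
\begin{equation}\label{RankOne}
\kappa[\Lambda]=\BB_v\oplus\operatorname{span}\{x^m\mid m\in S_v\}.
\end{equation}
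On the line $k_v=1$, the convex function $\phi$ attains its minimum exactly on a segment of lattice length $l_v$, the closure of the trace of $S_v$.
So if $m\in\Lambda\setminus S_v$ and $k=k_v(m)>0$, then for one choice of sign
\begin{equation}\label{Descent}
\phi(m/k\pm jv)<\phi(m/k)\qquad(1\leq j\leq l_v).
\end{equation}
We may normalize $p_v$, by a unit, to be a polynomial of degree $l_v$ in $z^{\pm1}$ with constant term $1$.
With the sign from \eqref{Descent}, $x^mp_v(x^v)^k$ is then $x^m$ plus terms of lower degree.

\begin{prop}\label{OneCurve}
We have the following:
\begin{enumerate}
\item If $P$ is adapted to $v$, then $\HH^v$ has a basis of elements $\theta^v_{\lambda,\sigma}\in b_{\lambda,\sigma}+F_{<\phi(\lambda)}$, where $\lambda$ avoids $S_v$ and $\sigma\in\Sigma_n$.
In particular, $\HH^v$ is a direct summand of $\HH$.
\item $\HH^v$ is the intersection of the $\HH^{C,1+\aaa_iz}$ over all $i$ with $v_i=v$.
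\end{enumerate}
\end{prop}

\begin{proof}
Let $\lambda$ avoid $S_v$ and put $k_i=k_v(\lambda_i)$.
Take $C$ to be the geodesic $k_v=\eta$, where $0<\eps\ll\eta\ll1$.
In $b^\eps_{\lambda,\sigma}$, the $i$th point crosses $C$ forward $[k_i]_+$ times.
At each of these crossings insert $p_v(C)$, normalized with the sign that \eqref{Descent} assigns to $\lambda_i$.
This defines $\theta^v_{\lambda,\sigma}\in\HH^v$.

Expanding gives $b_{\lambda,\sigma}$ plus multiples of braids in which $C^{j_{ir}}$ is inserted at the $r$th crossing of the $i$th point, with some $j_{ir}\neq0$.
After each forward crossing, the moving point traverses the annulus $\eta\leq k_v\leq1-\eta$, which contains neither $0$ nor a waiting point.
Inside this annulus we can straighten the inserted loops together with the arc that follows them.
The result is an $\eps$-path of length
\[
\sum_{k_i\leq0}\phi(\lambda_i)+\sum_{k_i>0}\ \sum_{r=1}^{k_i}\phi(\lambda_i/k_i+j_{ir}v)+O(\eta).
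\]
By \eqref{Descent} and Proposition \ref{Filt}(1), its class lies in $F_{<\phi(\lambda)}$ when $\eta$ and $\eps$ are small.

Let $M$ be the span of the $\theta^v_{\lambda,\sigma}$, and let $M'$ be the span of the $b_{\lambda,\sigma}$ with $\lambda$ not avoiding $S_v$.
By triangularity, $\HH=M\oplus M'$.
Consider
\[
\DD_{p}:=\bigoplus_{k\in\ZZ^n,\ \sigma\in\Sigma_n}\mathcal R\cdot\Big(\prod_{i=1}^n\prod_{r=1}^{[k_i]_+}p(\q^rx_i)\Big)y^k\sigma .
\]
This is the subalgebra of $\DD$ generated by $\mathcal R$, $\Sigma_n$, the $y_i^{-1}$ and the $p(\q x_i)y_i$.
By \eqref{Gens}, $M\subset\HH^v\subset\rr^{-1}(\DD_{p_v})$.
Suppose $0\neq f\in M'$ satisfies $\rr(f)\in\DD_{p_v}$.
Extend scalars to $\DV$ and divide $f$ by the largest possible power of $\varpi$.
The divisibility conditions defining $\DD_{p_v}$ persist, since $\overline{p}_v\neq0$.
As $p_v(x_i)$ is coprime to every $x_j-x_l$, we get $0\neq\overline f\in\BB_v^{\otimes n}\rtimes\Sigma_n$.
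But $\overline f\in\overline{M'}$, which contradicts \eqref{RankOne}.
Hence $M=\HH^v=\rr^{-1}(\DD_{p_v})$, proving (1).

A polygon adapted to a single vector always exists, so the last equality also holds for each factor of $p_v$.
Since $\mathcal R$ is a unique factorization domain, $\DD_{p_v}=\bigcap_i\DD_{1+\aaa_iz}$.
This proves (2).
\end{proof}

\section{The PBW theorem}

\subsection{Seeds and surfaces}\label{Surf}
Give the $\aaa_i$ nonzero values in a field of characteristic zero.
Take a smooth projective toric surface with character lattice $\Lambda$ that has, for each $v\in\s$, a boundary component along which $x^m$ has a pole of order $k_v(m)$.
For each $i$ in turn, blow up the point $1+\aaa_ix^{v_i}=0$ on the strict transform of the component of $v_i$.
Let $Y$ be the resulting surface, $D$ the strict transform of the boundary, $E_i$ the exceptional divisors, and $U=Y\setminus D$.
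Up to blowing up nodes, every Looijenga pair arises in this way \cite[Proposition 1.3]{GHK}.
The torus together with the exceptional curves in direction $v$ is the minimal resolution of $\operatorname{Spec}\BB_v$.
Therefore (cf.\ \cite{GHK2})
\begin{equation}\label{OU}
\OO(U)=\bigcap_{v\in\s}\BB_v .
\end{equation}

\begin{defn}
A polygon \textit{supports} $\s$ if, for each $v\in\s$, it has an edge on a line $k_v=c_v>0$ of lattice length at least $l_vc_v$.
The seed is \textit{positive} if some polygon supports it with all these inequalities strict.
\end{defn}

The seed of a positive pair is positive.
Indeed, by \cite[Lemma 6.9]{GHK} there is a divisor $L=\sum c_jD_j$ with all $c_j>0$ and all $L\cdot D_j>0$.
The divisor with the same coefficients on the toric surface has degree $L\cdot D_j+l_jc_j$ on the $j$th component, where $l_j$ is the number of points blown up there.
It is thus ample, and its polygon is as required.

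\begin{lem}\label{Adapt}
If $\s$ is positive and $P$ supports $\s$, then there are polygons arbitrarily close to $P$ that are adapted to every $v\in\s$.
\end{lem}

\begin{proof}
Heights and lengths of edges add under Minkowski sums, so a small perturbation makes the inequalities for $P$ strict.
In the interior of the edge for $v$, choose a segment $I_v$ of lattice length $l_vc_v$ with ends of irrational slope.
For small $\delta>0$, take the convex hull of $(1-\delta)P$ and all the $I_v$.
\end{proof}

For such a polygon the cones $S_v$ are pairwise disjoint, being cones over distinct edges.

\subsection{Two curves}
The next lemma does not involve any filtration.

\begin{lem}\label{TwoLem}
For distinct $v,w\in\s$, the quotient $\HH_\DV/(\HH^v_\DV+\HH^w_\DV)$ has no $\varpi$-torsion.
\end{lem}

\begin{proof}
It suffices to show that every element of $\overline{\HH^v}\cap\overline{\HH^w}$ lifts to $\HH^v_\DV\cap\HH^w_\DV$.
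Indeed, suppose $\varpi g=f_1+f_2$ with $f_1\in\HH^v_\DV$ and $f_2\in\HH^w_\DV$, and let $f$ lift $\overline f_1=-\overline f_2$.
Then $g=(f_1-f)/\varpi+(f_2+f)/\varpi$, and the two terms lie in the summands $\HH^v_\DV$ and $\HH^w_\DV$.
The algebra $\overline{\HH^v}\cap\overline{\HH^w}=(\BB_v\cap\BB_w)^{\otimes n}\rtimes\Sigma_n$ is generated by $\Sigma_n$ and the first tensor factor.
So we only have to lift $\BB_v\cap\BB_w$, placed in that factor.

Let $C,C'$ be geodesics of classes $v,w$ missing $\Delta$, disjoint from each other if $w=-v$.
Normalize $p_v$ to have constant term $1$ as a polynomial in $z^{\pm1}$, where the sign is such that $k_w(\pm v)\leq0$.
Normalize $p_w$ symmetrically.
The loops occurring in $p_v(C)$ then never cross $C'$ forward, and those in $p_w(C')$ never cross $C$ forward.

For $m\in\Lambda$, let $\gamma$ be a generic braid in which only the first point moves, along an almost straight loop of class $m$.
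Insert $p_v(C)$ at its forward crossings with $C$, and $p_w(C')$ at its forward crossings with $C'$.
Expanding the insertions of $p_w(C')$ first writes the result as a combination of elements $(\gamma')^{C,p_v}$, because each $\gamma'$ has the same forward crossings with $C$ as $\gamma$.
So the result lies in $\HH^v$, and by symmetry in $\HH^w$.
Its reduction is
\[
g_m:=x^m\,p_v(x^v)^{[k_v(m)]_+}\,p_w(x^w)^{[k_w(m)]_+}.
\]

It remains to see that the $g_m$ span $\BB_v\cap\BB_w$.
For $w=-v$ this is clear, row by row.
Otherwise let $f\in\BB_v\cap\BB_w$.
Every term of $g_m-x^m$ has a smaller value of $k_v+k_w$ than $x^m$.
Subtracting finitely many multiples of the $g_m$, we may thus assume that $f$ has no terms with both $k_v>0$ and $k_w>0$.
For $k>0$, the part of $f$ in the row $k_v=k$ is $p_v(x^v)^kg$ for some $g$ supported in that row.
By the normalization of $p_v$, $g$ is supported in $k_w\leq0$, so this part is a combination of the $g_m$.
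The same holds for the rows $k_w=k>0$.
What is left is supported where $k_v,k_w\leq0$, and there $g_m=x^m$.
\end{proof}

\subsection{All curves}
For any commutative $\LL$-algebra $\KK$, put
\[
\HH(\s;\KK):=\bigcap_{v\in\s}\HH^v_\KK\subset\HH_\KK,\qquad \HH(\s):=\HH(\s;\LL),\qquad \SH(\s;\KK):=e\HH(\s;\KK)e,
\]
the last whenever $e$ is defined.

\begin{thm}\label{PBW}
Let $\s$ be positive and let $P$ be adapted to every $v\in\s$.
Call $\lambda$ \emph{allowed} if it avoids every $S_v$.
\begin{enumerate}
\item For $\lambda$ allowed and $\sigma\in\Sigma_n$, there is a unique $\theta_{\lambda,\sigma}\in\HH(\s)$ such that $\theta_{\lambda,\sigma}-b_{\lambda,\sigma}$ involves only non-allowed indices.
It lies in $b_{\lambda,\sigma}+F_{<\phi(\lambda)}$.
\item The $\theta_{\lambda,\sigma}$ form a $\KK$-basis of $\HH(\s;\KK)$ for every $\KK$.
Thus $\HH(\s)$ is a free direct summand of $\HH$ and $\HH(\s;\KK)=\HH(\s)_\KK$.
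\item At $\ttt=1$, $\HH(\s)$ is $\HH_1(\s)^{\otimes n}\rtimes\Sigma_n$.
At $\q=\ttt=1$, over a field of characteristic zero, it is $\OO(U)^{\otimes n}\rtimes\Sigma_n$.
\end{enumerate}
\end{thm}

\begin{proof}
Proposition \ref{OneCurve}(1) gives the following upper bound, for any $\LL$-module $M$:
\begin{equation}\label{Lead}
\text{every leading index of a nonzero element of }\textstyle\bigcap_v(\HH^v\otimes M)\text{ is allowed.}
\end{equation}

\emph{Step 1: a simultaneous basis modulo $\varpi$.}
For $m\in S_v$, let $\psi_m:\kappa[\Lambda]\to\kappa$ be the coefficient of $x^m$ after projecting along $\BB_v$ in \eqref{RankOne}.
This is unambiguous because the cones are disjoint.
For $m$ in none of the cones, let $\psi_m$ be the ordinary coefficient of $x^m$.
By \ref{Cuts}, $\psi_m(x^{m'})=\delta_{mm'}$ whenever $\phi(m')\leq\phi(m)$.
Hence there is a dual basis $\{\vartheta_m\}$, with $\vartheta_m$ equal to $x^m$ plus lower terms, and $\BB_v$ is spanned by the $\vartheta_m$ with $m\notin S_v$.
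The elements $(\vartheta_{\lambda_1}\otimes\cdots\otimes\vartheta_{\lambda_n})\sigma$ form a basis of $\overline\HH$ in which all the $\overline{F_d}$ and $\overline{\HH^v}$ are coordinate subspaces.
Working one coordinate at a time, we obtain:
\begin{quote}
$(*)$ If $g_v\in\overline{F_d}$ satisfy $g_v-g_w\in\overline{\HH^v}+\overline{\HH^w}$ for all $v\neq w$, then there is a $g\in\overline{F_d}$ with $g-g_v\in\overline{\HH^v}$ for all $v$.
\end{quote}

\emph{Step 2: lifting.}
Fix $d$, and let $V=(F_d)_\DV$ and $V_v=V\cap\HH^v_\DV$.
These are finite free $\DV$-modules, and $\overline{V_v}=\overline{F_d}\cap\overline{\HH^v}$ by Proposition \ref{OneCurve}(1).
We claim that every element of $\bigcap_v\overline{V_v}$ lifts to $\bigcap_vV_v$.

Suppose $f\in V$ and $k\geq1$ are such that, for each $v$, we can write $f=f_v+\varpi^kg_v$ with $f_v\in V_v$ and $g_v\in V$.
Then $\varpi^k(g_v-g_w)=f_w-f_v$, so $g_v-g_w\in\HH^v_\DV+\HH^w_\DV$ by Lemma \ref{TwoLem}.
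By $(*)$ there is a $g\in V$ with $\overline g-\overline g_v\in\overline{V_v}$ for all $v$.
Now $f-\varpi^kg\in V_v+\varpi^{k+1}V$ for all $v$.
Iterating and passing to the limit proves the claim.

\emph{Step 3: descent.}
By Steps 1 and 2, the rank of $\bigcap_vV_v$ is at least the number of pairs $(\lambda,\sigma)$ with $\lambda$ allowed and $\phi(\lambda)\leq d$.
Since $\LL\subset\DV$, the same bound holds for the dimension of $(F_d)_\FF\cap\HH(\s;\FF)$, where $\FF$ is the fraction field of $\LL$.
By \eqref{Lead}, the projection of this space to the allowed coordinates is injective, and so it is bijective.
Taking $d=\phi(\lambda)$ gives $\theta_{\lambda,\sigma}$ over $\FF$.
Its image in $\HH\otimes(\FF/\LL)$ has no allowed coordinates, so it vanishes by \eqref{Lead}.
Thus $\theta_{\lambda,\sigma}$ lies in $\HH$, and hence in each of the summands $\HH^v$.
The remaining assertions of (1) and (2) are immediate from \eqref{Lead}.

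For (3), note that at $\ttt=1$ each $\HH^v$ is the wreath product of its rank one version.
The intersection therefore contains $\HH_1(\s)^{\otimes n}\rtimes\Sigma_n$.
For every allowed $\lambda$ and every $\sigma$, the latter contains an element of $b_{\lambda,\sigma}+F_{<\phi(\lambda)}$, built from the rank one basis.
By \eqref{Lead} the two are equal.
The last assertion follows from (2) and \eqref{OU}.
\end{proof}

\subsection{Consequences}

\subsubsection{Other filtrations}
\begin{cor}\label{FiltCor}
Let $\s$ be positive and let $P$ be any polygon supporting $\s$.
Then $F_d\cap\HH(\s)$ is a free direct summand of $\HH(\s)$ of finite rank, and its base change to $\KK$ is $(F_d)_\KK\cap\HH(\s;\KK)$.
\end{cor}

\begin{proof}
By Lemma \ref{Adapt}, the finite set $\{\lambda\mid\phi(\lambda)\leq d\}$ is also a sublevel set for the gauge of a polygon adapted to every $v$.
Apply Theorem \ref{PBW} to that polygon.
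\end{proof}

\begin{cor}
For the seed of a positive pair, $\HH(\s)$ is finitely generated and noetherian over the fraction field of $\LL$.
\end{cor}

\begin{proof}
Use the polygon of the divisor $L$ in \ref{Surf}.
Since $L$ is ample on its support, it is semiample by the Zariski--Fujita theorem, so $\gr\OO(U)$ is finitely generated.
By Corollary \ref{FiltCor}, $\gr\HH(\s;\DV)$ has finite free components and reduces to $(\gr\OO(U))^{\otimes n}\rtimes\Sigma_n$, which is finitely generated and noetherian.
Applying Nakayama's lemma in each degree, we see that it is finitely generated, as are its $\varpi$-saturated graded one-sided ideals.
Hence $\HH(\s;\DV)[\varpi^{-1}]$ is finitely generated and noetherian.
Both properties descend along field extensions.
\end{proof}

\subsubsection{Wreath products}\label{Klein}
Let $\s$ consist of $(1,0)$, $(0,1)$, $(-1,-1)$ with multiplicities $l_1,l_2,l_3$.
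The triangle with heights $c_1,c_2,c_3$ has edges of lattice length $c_1+c_2+c_3$.
Taking $c_j=1/l_j$, we see that $\s$ is positive if $\sum1/l_j>1$.
This is the condition for the star with arms of lengths $l_j-1$ to be a Dynkin diagram, and the diagram of every nontrivial finite $\Gamma\subset SL_2(\CC)$ has this form.

Here $Y$ is a blow-up of $\mathbb P^2$.
Let the parameters in each direction coincide, and let the three resulting points be collinear.
The line through them and the three exceptional chains contain a configuration of $(-2)$-curves in $U$ with that Dynkin diagram.
So $\operatorname{Spec}\OO(U)$ has a singularity $\CC^2/\Gamma$, and near it $\OO(U)^{\otimes n}\rtimes\Sigma_n$ is modeled on $\CC[\CC^{2n}]^{\Gamma^n}\rtimes\Sigma_n$.
By Theorem \ref{PBW}, the intersection of three cyclotomic DAHAs deforms this algebra flatly.
Up to torus translations, the deformation depends on $\q$, $\ttt$ and $l_1+l_2+l_3-2$ further parameters, the last number being the rank of the diagram.
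This matches the count for the symplectic reflection algebra of $\Sigma_n\wr\Gamma$.
As in \cite{BEF}, the factors $\Gamma$ have been averaged out while $\Sigma_n$ has not.

\section{Mutations}\label{MutSec}
In this section the seed is arbitrary.
Fix an index $i$, and put $v=v_i$, $\aaa=\aaa_i$ and $d_j=\det(v,v_j)$.
The \textit{mutation} $\s'$ of $\s$ at $i$ and its parameters are
\[
v_i'=-v,\quad \aaa_i'=\aaa^{-1},\qquad
v_j'=v_j+[d_j]_+v,\quad \aaa_j'=\aaa_j\aaa^{[d_j]_+}\quad(j\neq i).
\]
The $\aaa_j'$ are again coordinates on $\operatorname{Spec}\LL$.
Let $\HH^{(j)}=\HH^{C_j,1+\aaa_jz}$ with $C_j$ of class $v_j$, and define $\HH'^{(j)}$ in the same way from $v_j'$ and $\aaa_j'$.
By Proposition \ref{OneCurve}(2), $\HH(\s)=\bigcap_j\HH^{(j)}$ and $\HH(\s')=\bigcap_j\HH'^{(j)}$.
We use the presentation of $\HH$ attached to $C=C_i$.

\begin{thm}\label{Mut}
There is an isomorphism $\mu:\HH^{(i)}\to\HH'^{(i)}$ which fixes the $T_k$ and $X_k$ and satisfies
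\[
\mu\big(\pi(1+\aaa X_n)\big)=\pi,\qquad \mu(\pi^{-1})=(1+\aaa X_n)\pi^{-1}.
\]
It maps $\HH^{(i)}\cap\HH^{(j)}$ onto $\HH'^{(i)}\cap\HH'^{(j)}$ for every $j$.
In particular, $\mu:\HH(\s)\cong\HH(\s')$.
\end{thm}

\begin{proof}
Write $\LL=\LL_0[\aaa^{\pm1}]$, where $\LL_0$ is generated by the other variables and their inverses, and let $\LL_1=\LL_0\otimes_{\ZZ[\q^{\pm1}]}\QQ(\q)$.
Let $f_\pm$ be the power series in $(\aaa z)^{\pm1}$ over $\QQ(\q)$ with constant term $1$ such that
\[
f_\pm(z)=\big(1+(\aaa z)^{\pm1}\big)f_\pm(\q^{-1}z).
\]
Put $G_\pm=\prod_kf_\pm(X_k)\in\HH_{\LL_1}[[\aaa^{\pm1}]]$.
Being symmetric in the $X_k$, these commute with the affine Hecke algebra.
The relation $\pi X_n=\q X_1\pi$ gives
\[
G_\pm\pi G_\pm^{-1}=\pi\big(1+(\aaa X_n)^{\pm1}\big)^{-1}.
\]
Conjugation by $G_+$ thus acts on the generators \eqref{Gens} of $\HH^{(i)}$ by the stated formulas.
The images generate $\HH'^{(i)}$, since reversing $C$ exchanges forward and backward crossings and replaces the loop $X_n$ by $X_n^{-1}$.
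This defines $\mu$.

Let $\tau$ be the automorphism of $\HH$ that fixes the affine Hecke algebra and sends $\pi$ to $\aaa\pi X_n$.
It is the Dehn twist along $C$, followed by multiplication by $\aaa^{k_v(m)}$ in degree $m$.
Hence $\tau^{-1}(\HH^{(j)})$ is the subalgebra with vector $v_j+d_jv$ and parameter $\aaa_j\aaa^{d_j}$.
Comparing on generators, we see that conjugation by $G_-$ restricts to $\tau\mu$ on $\HH^{(i)}$.

Let $j\neq i$ and $f\in\HH^{(i)}\cap\HH^{(j)}$.
Suppose first that $d_j\leq0$.
A straight loop of class $v$ never crosses $C_j$ forward, since $k_{v_j}(v)=d_j$.
It follows that $X_1,\ldots,X_n\in\HH^{(j)}$.
The algebra $\HH^{(j)}$ is defined over $\LL_0$, so $\mu(f)=G_+fG_+^{-1}$ lies in $\HH^{(j)}_{\LL_1}((\aaa))$.
It also lies in $\HH$, of which $\HH^{(j)}$ is a direct summand.
Thus $\mu(f)\in\HH^{(j)}=\HH'^{(j)}$.
If $d_j>0$, then the $X_k^{-1}$ lie in $\HH^{(j)}$ instead.
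The same argument with $G_-$ gives $\tau\mu(f)\in\HH^{(j)}$, that is, $\mu(f)\in\tau^{-1}(\HH^{(j)})=\HH'^{(j)}$.

Finally, let $\mu'$ be the corresponding map for the mutation of $\s'$ at $i$.
On generators, $\mu'\mu=\tau^{-1}$.
The twice mutated data are $v_j+d_jv$ and $\aaa_j\aaa^{d_j}$, so $\mu'\mu$ maps $\HH^{(i)}\cap\HH^{(j)}$ onto the twice mutated intersection.
As $\mu'$ is injective and maps $\HH'^{(i)}\cap\HH'^{(j)}$ into the latter, the restriction of $\mu$ is onto.
\end{proof}

At $\q=\ttt=1$, $\mu$ is the cluster transformation $x^m\mapsto x^m(1+\aaa x^v)^{-k_v(m)}$ in each tensor factor.
Geometrically this is an \textit{elementary transformation} of the toric model \cite{GHK2}, which keeps $U$ and the $E_j$, $j\neq i$.
We use the following theorem.

\begin{thm}[{\cite[Proposition 3.27]{HK}}]\label{HKThm}
Any two toric models of a Looijenga pair are related by a sequence of toric blow-ups and elementary transformations.
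\end{thm}

\noindent
Thus the birational map between the two tori is a composite of mutations and an isomorphism of tori, and this composite carries one seed with its parameters to the other, up to renumbering.

Isomorphisms of tori lift to $\HH$ as follows.
A translation lifts to a rescaling of the $\Lambda$-graded components.
An element $g\in SL_2(\ZZ)$ lifts to a diffeomorphism of $\TT$ fixing $\Delta$.
If $\det g=-1$, compose time reversal of braids with a diffeomorphism that induces $-g$ on $\Lambda$ and preserves $\Delta$, $0$ and the base configuration.
Each of these two operations reverses the senses of rotation in the local relations, so their composite is an $\LL$-linear \textit{anti}-automorphism.
It replaces the data $(v,\aaa)$ of a cyclotomic subalgebra by $(-gv,\aaa^{-1})$, just as $x^m\mapsto x^{gm}$ does for $\BB_v$.
All these lifts fix $e$, and so does $\mu$.

\begin{cor}
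Let $\s$ and $\s'$ be the seeds of two toric models of a positive pair over $\CC$, inducing the same orientation of $D$.
Then $\HH(\s;\CC)\cong\HH(\s';\CC)$ for all $\q,\ttt\in\CC^\times$.
\end{cor}

\begin{proof}
Mutations preserve the orientation, so the isomorphism of tori above has determinant $1$.
All intermediate seeds are positive.
Combine Theorems \ref{Mut} and \ref{HKThm}, and specialize using Theorem \ref{PBW}(2).
\end{proof}

\section{Integrable systems}\label{IntSec}
From now on the $\aaa_i$ are complex numbers and $\kappa=\CC(\xi)$, so that $\CC(\q,\ttt)\subset\DV[\varpi^{-1}]$.

\subsection{Elliptic seeds}

\begin{defn}\label{EllDef}
A seed with $N\geq4$ is \textit{elliptic} if there is a lattice polygon $P$ whose edges are indexed by the $v\in\s$, the edge for $v$ lying on $k_v=c_v$ and having lattice length $l_vc_v$, with $c_v=1$ for some $v$.
The parameters are \textit{balanced} if $\prod_i\aaa_i^{c_{v_i}}=1$.
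\end{defn}

These are $T$-polygons, and the geometry in the next lemma is standard (cf.\ \cite{Lutz}).
For example, the seeds of \ref{Klein} with $(l_1,l_2,l_3)=(3,3,3),(2,4,4),(2,3,6)$ are elliptic, with heights $(1,1,1),(2,1,1),(3,2,1)$.
We filter by the polygon $P$.
The component $\gr_d\CC[\Lambda]$ is spanned by the lattice points on the boundary of $dP$.
Call an element of it \textit{divisible} if its part on each edge is a multiple of $p_v(x^v)^{dc_v}$.
Leading terms of functions on $U$ are divisible.

\begin{lem}\label{EllLem}
Let $\s$ be elliptic, with very general balanced parameters.
Then $\OO(U)=\CC[h]$ for a function $h$ with Newton polygon $P$, and every divisible element is a multiple of the leading term of a power of $h$.
The map $h:U\to\mathbb A^1$ is a proper elliptic fibration with a section and irreducible fibers.
\end{lem}

\begin{proof}
The degree of $p_v^{dc_v}$ equals the length of the corresponding edge of $dP$.
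So if a divisible element is nonzero on an edge, it is nonzero at both ends, and it is determined on that edge by its value at one end.
Going around the polygon, we find that nonzero divisible elements are unique up to scalars and exist only when $dP$ is a lattice polygon.
Since some $c_v=1$, this means $d\in\ZZ$.

Let $L=\sum c_jD_j$, where the $c_j$ are the values of the support function of $P$.
Then $L\cdot D_j=0$ for all $j$.
The balancing condition says that the polynomials $p_v^{c_v}$ can be scaled to agree at all vertices of $P$, that is, that $\OO(L)|_D$ is trivial.
As $K_Y=-D$, we have $H^2(L-D)=H^2(L)=0$, and so $H^1(L)$ surjects onto $H^1(\OO_D)=\CC$.
Since $\chi(L)=1$, it follows that $h^0(L)\geq2$.
This provides a nonconstant $h$, and the first paragraph gives the first assertion.

The leading term of $h$ is a nowhere vanishing section of $\OO(L)|_D$, so $h$ extends to a morphism $Y\to\mathbb P^1$ with fiber $L$ at infinity.
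An $E_i$ with $c_{v_i}=1$ is a section, and the fibers have genus one because $K_U=0$.
A reducible fiber in $U$ would contain a $(-2)$-curve $Z$.
The class of $\OO(Z)|_D$ in $\operatorname{Pic}^0(D)=\CC^\times$ is trivial, and up to sign and inversion it equals $\prod_i\aaa_i^{Z\cdot E_i}$.
For very general balanced parameters, this forces $(Z\cdot E_i)_i$ to be proportional to $(L\cdot E_i)_i$.
The $D_j$ and $E_i$ generate $\operatorname{Pic}(Y)$, so $Z$ is proportional to $L$, contradicting $Z^2=-2$.
\end{proof}

Let $\iota$ be fiberwise inversion with respect to a section.
It is an automorphism of the relatively minimal model of $(Y,D)$, which is a Looijenga pair with the same interior $U$.
It reverses the volume form.
It acts trivially on $H^0(U,\OO)$ and by $-1$ on the free $\CC[h]$-module $H^1(U,\OO)$, as one sees on the generic fiber.
By the K\"unneth formula,
\begin{equation}\label{Sign}
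\iota\text{ acts by }+1\text{ on }H^0(U^n,\OO)\text{ and by }-1\text{ on }H^1(U^n,\OO).
\end{equation}

\subsection{Commuting Hamiltonians}

\begin{thm}\label{Int}
Let $\s$ be elliptic, with very general balanced parameters.
Then $\SH(\s;\CC(\q,\ttt))$ is a commutative polynomial ring in $n$ variables.
Over $\DV$, it has generators that reduce to the elementary symmetric functions of $h_1,\ldots,h_n$, where $h_k$ is $h$ in the $k$th tensor factor.
\end{thm}

\begin{proof}
\emph{Step 1: a \v Cech complex.}
This step applies to the seed of any toric model of the pair, and we denote it by $\s$ as well.
There are no $(-2)$-curves in $U$, so the $E_j$ are disjoint irreducible curves.
Each of them meets every fiber of $h$.
For $\emptyset\neq J\subset\{1,\ldots,N\}$, let $\s\setminus J$ be the seed with these indices deleted.
Contracting the $E_j$, $j\in J$, makes $L^2$ positive, so $\s\setminus J$ is positive.
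Its surface $U_J=U\setminus\bigcup_{j\in J}E_j$ contains no complete curves and is therefore affine \cite[Lemma 6.9]{GHK}.

Form the complex of torsion-free $\DV$-modules
\[
\CX^p(\s):=\bigoplus_{|J|=p+1}\SH(\s\setminus J;\DV),
\]
with differential $\partial$ the alternating sum of inclusions.
Let $\CX_{(i)}(\s)$ be the quotient complex in which only the $J$ with $i\notin J$ are kept.
For each $v$ there is a $j\neq i$ with $v_j\neq v$, since otherwise one of $x^{\pm v}$ would be a non-proper function on $U$.
Hence both complexes have $H^0=\SH(\s;\DV)$.

By Theorem \ref{PBW}, their reductions are the $\Sigma_n$-invariants in the \v Cech complexes of $\OO$ for the affine open sets $U_{\{j\}}^n\subset U^n$, with $j$ arbitrary and with $j\neq i$, respectively.
The complement of the union of these sets is empty or has codimension at least $N-1\geq3$.
So for both reduced complexes,
\begin{equation}\label{Cech}
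H^p=H^p(U^n_\kappa,\OO)^{\Sigma_n}\qquad(p=0,1).
\end{equation}
By Theorem \ref{Mut}, the mutation at $i$ gives an isomorphism $\CX_{(i)}(\s)\cong\CX_{(i)}(\s')$.
Modulo $\varpi$ it is the identification of functions on the same open sets $U_J^n$, so it respects \eqref{Cech}.

\emph{Step 2: the obstructions vanish.}
We define Bockstein maps $\beta_k:H^0(\overline\CX)\to H^1(\overline\CX)$ inductively.
If $\beta_1,\ldots,\beta_{k-1}$ vanish, then every $\overline f\in H^0(\overline\CX)$ has a lift $f\in\CX^0$ with $\partial f\in\varpi^k\CX^1$.
Let $\beta_k(\overline f)$ be the class of $\varpi^{-k}\partial f$.
It does not depend on the lift, because $\beta_{k-1}=0$, and it is natural with respect to maps of complexes.

Apply Theorem \ref{HKThm} to our toric model and its pullback by $\iota$.
This factors $\iota$ as a sequence of mutations $\s=\s_0,\s_1,\ldots,\s_r$, followed by an isomorphism of tori that takes $\s_r$ and its parameters back to those of $\s$.
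The isomorphism has determinant $-1$, since $\iota$ reverses the volume form.
Step 1 and the lifts of Section \ref{MutSec} give a chain of $\DV$-linear maps of complexes
\[
\CX(\s_0)\to\CX_{(i_1)}(\s_0)\cong\CX_{(i_1)}(\s_1)\leftarrow\CX(\s_1)\to\cdots\leftarrow\CX(\s_r)\cong\CX(\s_0).
\]
Modulo $\varpi$, all of them are isomorphisms on $H^0$ and $H^1$, and the composite is the action of $\iota$ on \eqref{Cech}.
Therefore $\beta_k$ commutes with $\iota$, and \eqref{Sign} gives $\beta_k=-\beta_k$.
By induction, all the $\beta_k$ vanish.
The same chain gives an $\DV$-linear anti-automorphism $\tilde\iota$ of $\SH(\s;\DV)$, which is the identity modulo $\varpi$.

\emph{Step 3: lifts of bounded degree.}
The polygon $P$ supports every $\s\setminus J$.
By Corollary \ref{FiltCor}, $F_d\CX$ is a complex of finite free $\DV$-modules with reduction $F_d\overline\CX$.
We claim that a coboundary $\partial\overline g\in F_d\overline\CX{}^1$ is the coboundary of an element of $F_d\overline\CX{}^0$.
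If the components of $\overline g$ have maximal degree $d'>d$, then they all have the same image in $\gr_{d'}$.
This image lies in
\[
\bigcap_j\big(\gr\OO(U_{\{j\}})\big)^{\otimes n}=\Big(\bigcap_j\gr\OO(U_{\{j\}})\Big)^{\otimes n}.
\]
The homogeneous elements of $\bigcap_j\gr\OO(U_{\{j\}})$ are divisible, as we see on the edge for $v$ by choosing $j$ with $v_j\neq v$.
By Lemma \ref{EllLem}, we can lower $d'$ by subtracting from $\overline g$ a symmetric polynomial in $h_1,\ldots,h_n$.
This leaves $\partial\overline g$ unchanged, and the claim follows.

Let $\overline f\in\kappa[h_1,\ldots,h_n]^{\Sigma_n}$ have degree at most $d$, and suppose it has a lift $f\in F_d\CX^0$ with $\partial f\in\varpi^k\CX^1$.
Since $\beta_k=0$, the claim provides a $g\in F_d\CX^0$ with $\partial(f-\varpi^kg)\in\varpi^{k+1}\CX^1$.
In the limit we obtain a lift of $\overline f$ to $F_d\SH(\s;\DV)$.
As $\SH(\s;\DV)$ is $\varpi$-saturated in $\HH_\DV$, we conclude that
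\begin{equation}\label{Flat}
F_d\SH(\s;\DV)\big/\varpi=F_d\,\kappa[h_1,\ldots,h_n]^{\Sigma_n}\qquad\text{for all }d.
\end{equation}

\emph{Step 4: commutativity.}
We use Gelfand's trick.
If $\SH(\s;\DV)$ is not commutative, let $k$ be maximal such that all commutators are divisible by $\varpi^k$.
The reduction of $\varpi^{-k}[f,g]$ then depends only on $\overline f$ and $\overline g$, and it is not identically zero.
But $\tilde\iota$ is the identity modulo $\varpi$ and satisfies $\tilde\iota[f,g]=-[\tilde\iota f,\tilde\iota g]$.
So this reduction equals its own negative, a contradiction.

Finally, lift the $k$th elementary symmetric function to $F_k\SH(\s;\DV)$ for $k=1,\ldots,n$.
By \eqref{Flat} and Nakayama's lemma, the monomials of weighted degree at most $d$ in these lifts form a basis of $F_d\SH(\s;\DV)$.
Thus $\SH(\s;\DV)$ and its associated graded are polynomial rings.
The formation of $\SH(\s;-)$ and its filtration commutes with field extensions, and a connected graded algebra that becomes a polynomial ring after a field extension is already one.
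Hence $\SH(\s;\CC(\q,\ttt))$ is a commutative algebra whose associated graded is a polynomial ring in $n$ variables, and the theorem follows.
\end{proof}

Applying the polynomial representation gives $n$ commuting, algebraically independent $\q$-difference operators in $n$ variables.
This completes the proof of the Main Theorem.

\end{document}
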